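\documentclass[10pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\DD}{{\mathcal D}}
\newcommand{\KK}{{\mathcal K}}
\newcommand{\GG}{{\mathcal G}}
\newcommand{\HH}{{\mathcal H}}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\phi}{\varphi}

\begin{document}

\title[Eigenvectors of the quantized standard map]
{Localization of eigenvectors on invariant circles for the quantized standard map}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that for every sufficiently small non-zero kick strength $K$ and every large dimension $N$, all but a small proportion of the eigenvectors of the quantized standard map are, up to $\OO(N^{-\infty})$, combinations of two WKB states on a symmetric pair of KAM circles. The proportion tends to zero with $K$, and there are no exceptional values of $K$ or $N$. In particular, the map is not quantum ergodic in any eigenbasis or along any subsequence. We also prove that this last statement is false when $K=0$.
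\end{abstract}

\maketitle

\section{Introduction}\label{intro}

Let $\T=\R/\Z$, $e(t)=e^{2\pi i t}$ and $V(q)=(2\pi)^{-2}\cos 2\pi q$. The standard map with kick strength $K$ is the area-preserving map of $\T^2$ given by
\begin{equation}\label{classical}
(q,p)\longmapsto (q+p',p'),\qquad p'=p-KV'(q)=p+\frac{K}{2\pi}\sin 2\pi q .
\end{equation}
Let $\HH_N$ be the space of functions on $N^{-1}\Z/\Z$, with normalized counting measure. It has the orthonormal basis $e(lq)$, $-N/2<l\le N/2$, and we put $De(lq)=l\,e(lq)$. The quantization of (\ref{classical}), also called the kicked rotor on the torus \cite{Iz}, is the unitary operator
\begin{equation}\label{quantum}
U_N=e\big(-D^2/2N\big)\,e\big(-NKV(q)\big):\HH_N\rightarrow\HH_N .
\end{equation}
The observable $e(aq+bp)$, $(a,b)\in\Z^2$, is quantized by $T_N(a,b)=e(aq)e(bD/N)$. A sequence of orthonormal eigenbases $\psi_1,\dots,\psi_N$ of $U_N$ is {\em quantum ergodic} if
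\begin{equation}\label{qe}
\frac1N\sum_{j=1}^N|\langle T_N(a,b)\psi_j,\psi_j\rangle|^2\longrightarrow0\qquad\mbox{for all }(a,b)\ne(0,0).
\end{equation}

For small $K$, most of $\T^2$ is filled by invariant KAM circles. Percival \cite{Pe} and Berry \cite{Be} predicted that the regular part of such a phase space carries a corresponding share of the eigenfunctions, each localized on invariant tori. Quasimodes with this property are classical \cite{CV,La,Po}. However, as Arnold \cite{Ar} pointed out, a quasimode need not be close to a mode. If many quasi-eigenvalues nearly coincide, the true eigenfunctions can be spread over all of the corresponding tori. The closest results on true eigenfunctions that we know of are the following.
\begin{itemize}
\item (i) Marklof and O'Keefe \cite{MO} prove a Weyl law, and quantum ergodicity on the ergodic components, for maps with sharply divided phase space. Their application is to linked twist maps.
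\item (ii) For generic one-parameter families of KAM Hamiltonians, Gomes \cite{Go} proves that quantum ergodicity fails for almost every parameter. In two dimensions, Gomes and Hassell \cite{GH} prove that for almost every parameter, almost every KAM torus receives positive mass from some sequence of eigenfunctions.
\end{itemize}
The results in (ii) separate eigenvalues by varying the parameter, following Hassell \cite{Ha}, and so they do not apply to any specified system. Bourgain's localization theorem for the kicked rotor \cite{Bo} concerns a fixed Planck constant. To our knowledge, it has been open whether (\ref{quantum}) is quantum ergodic for any specified $K\ne0$.

In this article we decide this for all small $K\neq 0$, and we identify most of the eigenvectors. Our results go beyond (ii) in three respects:

1) They hold for {\em every} small $K\ne0$ and {\em every} large $N$. No parameter is averaged.

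2) The eigenvectors have {\em all} of their mass on a pair of circles, and they are determined to every order in $N^{-1}$.

3) The description covers a proportion of the eigenbasis which tends to one as $K\to0$.

We first fix some terminology. Let $\Gamma_\omega$ be a smooth invariant graph over the $q$-circle with Diophantine rotation number $\omega$, and let $\mu_\omega$ be its invariant probability measure. The symmetry $(q,p)\mapsto(-q,-p)$ carries these to $\Gamma_{-\omega}$ and $\mu_{-\omega}$.

\begin{definition}\label{wkb}
A {\em WKB state} on $\Gamma_\omega$ is a unit vector $a(q)e(N\phi(q))\in\HH_N$, where $a$ and $\phi'$ are periodic with all derivatives bounded uniformly in $N$, $N\int_0^1\phi'\,dq\in\Z$, the graph of $\phi'$ is within $\OO(N^{-1})$ of $\Gamma_\omega$, and $|a|^2$ is within $\OO(N^{-1})$ of the density of the projection of $\mu_\omega$.
\end{definition}

\begin{theorem}\label{main}
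For every $\eta\in(0,1)$ there are $K_0,B>0$ and a compact set $\DD\subset(0,\frac12)$ of Diophantine numbers with the following property. Let $0<|K|<K_0$ and $N\ge N_0(K,\eta)$. Then there is a set $\GG_N$ of at least $(1-\eta)N/2$ integers and, for each $k\in\GG_N$, a number $z_k$ of modulus one and a WKB state $w_k$ on a circle $\Gamma_\omega$, $\omega=\omega(k,N)\in\DD$, such that:
\begin{itemize}
\item (i) The discs $|z-z_k|\le N^{-B}$ are disjoint. Each contains exactly two eigenvalues of $U_N$, counted with multiplicity, and both are $z_k+\OO(N^{-\infty})$.
\item (ii) Every unit eigenvector with eigenvalue in this disc has the form
$$\psi=\alpha w_k+\beta w_{-k}+\OO(N^{-\infty}),\qquad|\alpha|^2+|\beta|^2=1,$$
where $w_{-k}(q)=w_k(-q)$.
\end{itemize}
The errors are uniform in $k$.
\end{theorem}

Thus (ii) describes at least $(1-\eta)N$ members of every orthonormal eigenbasis. In terms of phase space distributions, one gets

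\begin{theorem}\label{notqe}
There is $K_0>0$ such that for $0<|K|<K_0$ and every choice of orthonormal eigenbases,
$$\liminf_{N\to\infty}\frac1N\sum_{j=1}^N|\langle T_N(0,1)\psi_j,\psi_j\rangle|^2\ge\frac14 .$$
So $U_N$ is not quantum ergodic along any subsequence. Moreover, the eigenvectors in Theorem \ref{main} satisfy $\|\psi\|_{L^\infty}\le2$, and each of their semiclassical measures is of the form $t\mu_\omega+(1-t)\mu_{-\omega}$ with $\omega\in\DD$ and $0\le t\le1$.
\end{theorem}

Invariant circles alone cannot give such a result. When $K=0$ they foliate $\T^2$, and yet there are quantum ergodic eigenbases along a sequence of $N$ (see section \ref{example}). The eigenvalues in that case are $e(-k^2/2N)$, and the quadratic phase produces large multiplicities. The kick changes this phase to
$$\frac{k^2}{2N}+\frac{NK^2}{64\pi^2}\,F_N(k/N),$$
where $F_N$ is close to the {\em transcendental} function $F_0(x)=(\sin\pi x)^{-2}$. We show that this destroys almost all coincidences. Below, $\|t\|$ denotes the distance from a real number $t$ to $\Z$.

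\begin{theorem}\label{count}
Let $J\subset(0,\frac12)$ be a compact interval. There are $m,A\in{\mathbb N}$ and $\delta>0$, depending only on $J$, with the following property. Let $\Lambda>0$, and let $F_N$ be real functions, bounded in $C^r(J)$ for every $r$, with $\|F_N-F_0\|_{C^m(J)}\le\delta$. Then the number of pairs of distinct integers $k,k'\in NJ$ with
\begin{equation}\label{coincidence}
\big\|\Lambda N^2\big(F_N(k/N)-F_N(k'/N)\big)\big\|\le N^{-A}
\end{equation}
is $\OO(N^{3/4})$. The implied constant depends on $J$, $\Lambda$ and the $C^r$ bounds.
\end{theorem}

The proof uses the determinant method of Bombieri and Pila \cite{BP}, in the form used for surfaces in \cite{Pi}, together with Jarn\'{\i}k's argument for convex arcs \cite{Ja}. The counting theorems for analytic or definable sets \cite{Pi,PW} do not apply directly, since $F_N$ is only smooth, depends on $N$, and satisfies (\ref{coincidence}) only approximately. We use instead a condition on finitely many derivatives, which $F_N$ inherits from $F_0$.

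\begin{remark}
We do not prove Percival's prediction in full. For fixed $K$, the resonance zones carry a small positive proportion of the spectrum. We do not describe those eigenvectors, and we cannot exclude that they mix with a comparable number of KAM states. Both losses are included in $\eta$.
\end{remark}

\section{Eigenvectors along invariant circles}\label{circles}

In this section we prove Theorems \ref{main} and \ref{notqe}, assuming Theorem \ref{count}. Put
$$\gamma=\eta/60,\qquad J=[\gamma,\tfrac12-\gamma],\qquad J'=[\tfrac\gamma2,\tfrac12-\tfrac\gamma2],$$
and let $m,A,\delta$ be given by Theorem \ref{count}. We decrease $K_0$ finitely many times below, depending only on $\eta$. Errors of the form $\OO(K^j)$ have constants depending only on $\eta$. Errors involving $N$ may also depend on $K$.

\subsection{The KAM circles.}
Let $\DD_\gamma=\{\omega\in[0,1];\ \|n\omega\|\ge\gamma n^{-2}\mbox{ for all }n\ge1\}$. We use the Whitney smooth version of the KAM theorem (Lazutkin \cite{La} and P\"oschel \cite{Pos}; see \cite{Sh} for symplectic maps). For the map (\ref{classical}) it reads as follows.

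\medskip
{\em Given $\gamma>0$ and $m'\in{\mathbb N}$, there is $C>0$ such that for all sufficiently small $|K|$ there is a real $u\in C^\infty(\T\times[0,1])$ with $\|u\|_{C^{m'}}\le C|K|$ and}
\begin{equation}\label{kam}
u(\vartheta+\omega,\omega)-2u(\vartheta,\omega)+u(\vartheta-\omega,\omega)=-KV'\big(\vartheta+u(\vartheta,\omega)\big)\quad\mbox{{\em for} }\omega\in\DD_\gamma .
\end{equation}

We suppress the second argument of $u$. After a translation in $\vartheta$, we may assume that $u$ has mean zero in $\vartheta$. Let $\DD$ be the perfect kernel of $\DD_\gamma\cap[2\gamma,\frac12-2\gamma]$. Then $|\DD|\ge\frac12-8\gamma$. Since $\DD$ has no isolated points, a smooth function which vanishes for $\omega\in\DD$ vanishes there to infinite order.

Fix a smooth function $\chi$ with $\chi=0$ on $[0,\frac14]$ and $\chi=1$ on $[\frac12,\infty)$. For $f=\sum f_n(\omega)e(n\vartheta)$, define
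$$R_1f=\sum_{n\ne0}\frac{\chi(n^2\|n\omega\|/\gamma)}{e(n\omega)-1}f_n\,e(n\vartheta),\qquad
R_2f=\sum_{n\ne0}\frac{\chi(n^2\|n\omega\|/\gamma)}{4\sin^2\pi n\omega}f_n\,e(n\vartheta).$$
Each $\omega$-derivative of these multipliers grows polynomially in $n$. So $R_1$ and $R_2$ act on $C^\infty(\T\times J')$, with a finite loss of derivatives in each $C^r$ norm. By (\ref{kam}), $u=KR_2[V'(\vartheta+u)]$ for $\omega\in\DD_\gamma$. We replace $u$ by the right side for all $\omega\in J'$, which preserves (\ref{kam}). If $m'$ was chosen large enough, then
\begin{equation}\label{firstorder}
u=\frac{KV'(\vartheta)}{4\sin^2\pi\omega}+\OO(K^2)\qquad\mbox{in }C^{m+3}(\T\times J').
\end{equation}

For $\omega\in J'$, put $Q(\vartheta)=\vartheta+u(\vartheta)$ and define $\phi=\phi_\omega$ by
$$\phi'(Q(\vartheta))=\omega+u(\vartheta)-u(\vartheta-\omega),\qquad\phi(0)=0 .$$
For $\omega\in\DD$, the graph of $\phi'$ is the invariant circle $\Gamma_\omega$, and $\mu_\omega=d\vartheta$. For all $\omega\in J'$, set
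$$I(\omega)=\int_0^1\phi'(q)\,dq,\qquad
L(\omega)=\int_0^1\Big[\tfrac12\big(Q(\vartheta+\omega)-Q(\vartheta)\big)^2-KV(Q(\vartheta))\Big]d\vartheta .$$
We have $\int V=0$ and $\int (V')^2=1/8\pi^2$. So (\ref{firstorder}) gives, in $C^{m+1}(J')$,
$$I(\omega)=\omega+\OO(K^2),\qquad L(\omega)=\frac{\omega^2}2-\frac{K^2}{64\pi^2\sin^2\pi\omega}+\OO(K^3).$$
In particular, $I$ is a diffeomorphism onto an interval containing $J$. Also, $I(\DD)$ lies in the interior of $J$ and has measure at least $\frac12-9\gamma$. Define $S$ by $S(I(\omega))=\omega I(\omega)-L(\omega)$. Since $\omega I-\frac12\omega^2=\frac12I^2-\frac12(I-\omega)^2$, we get
\begin{equation}\label{action}
S(x)=\frac{x^2}2+\frac{K^2}{64\pi^2}F_0(x)+\OO(K^3)\qquad\mbox{in }C^m(J).
\end{equation}

\subsection{The quasimodes.}
Let $\KK_N$ be the set of integers $k$ with $\dist(k/N,I(\DD))\le1/N$. For large $N$ we have $\KK_N\subset NJ$ and
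\begin{equation}\label{many}
\#\KK_N\ge N|I(\DD)|\ge(\tfrac12-9\gamma)N .
\end{equation}
The following is the usual KAM quasimode construction \cite{CV,La}, carried out for the map (\ref{quantum}).

\begin{proposition}\label{quasi}
There are real functions $S_N$ with $S_N=S+\OO(N^{-2})$ in every $C^r(J)$, and WKB states $w_k$, $k\in\KK_N$, such that
$$\|(U_N-z_k)w_k\|_{\HH_N}=\OO(N^{-\infty}),\qquad z_k=e\big(-NS_N(k/N)\big).$$
The $l$-th Fourier coefficient of $w_k$ is $\OO(N^{-\infty})$ when $|l-k|\ge C|K|N$, where $C$ depends only on $\eta$.
\end{proposition}

\begin{proof}
We first work on $L^2(\T)$ with the unitary operator $U$ given by the formula (\ref{quantum}), where now $D=(2\pi i)^{-1}\partial_q$. For smooth periodic $w$,
\begin{equation}\label{kernel}
Uw(q')=e^{-i\pi/4}\sqrt N\int_\R e\Big(N\big[\tfrac12(q'-q)^2-KV(q)\big]\Big)w(q)\,dq
\end{equation}
as an oscillatory integral. Let $k\in\KK_N$ and $\omega=I^{-1}(k/N)$. Then $\dist(\omega,\DD)=\OO(N^{-1})$ and $e(N\phi)$ is periodic. Define a unitary operator $W$ on $L^2(\T)$ by
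$$Wb(q)=b(\vartheta)\,Q'(\vartheta)^{-1/2}\,e(N\phi(q)),\qquad q=Q(\vartheta).$$

Take $w=Wb$ in (\ref{kernel}). The critical point equation is $q'=f(q)$, where
$$f(q)=q+\phi'(q)-KV'(q),$$
and the second derivative of the phase is $f'(q)\in[\frac12,2]$. The critical value is $\phi(f(q))+H(q)$, where
$$H(q)=\tfrac12(f(q)-q)^2-KV(q)+\phi(q)-\phi(f(q)).$$
For $\omega\in\DD$, equation (\ref{kam}) gives $f(Q(\vartheta))=Q(\vartheta+\omega)$ and $\phi'(f(q))=f(q)-q$. It follows that $H'=0$. The function $\phi(Q(\vartheta))-I(\omega)\vartheta$ is periodic, so averaging $H$ in $\vartheta$ gives $H=L(\omega)-\omega I(\omega)$. Thus
\begin{equation}\label{identities}
f(Q(\vartheta))=Q(\vartheta+\omega),\qquad H=-S(I(\omega))\qquad\mbox{for }\omega\in\DD .
\end{equation}
These identities hold to infinite order on $\DD$. For our value of $\omega$, they therefore hold up to $\OO(N^{-\infty})$ with all derivatives.

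Integrate by parts away from the critical point, and apply stationary phase with parameters (\cite{Ho}, Theorem 7.7.6) near it. This gives the uniform expansion
\begin{equation}\label{expansion}
(W^{-1}UWb)(\vartheta+\omega)\sim e\big(-NS(k/N)\big)\sum_{j\ge0}N^{-j}(M_jb)(\vartheta).
\end{equation}
Here the $M_j$ are differential operators in $\vartheta$ with coefficients in $C^\infty(\T\times J')$. We can take $M_0=1$, because $f'(Q(\vartheta))Q'(\vartheta)=Q'(\vartheta+\omega)$ up to $\OO(N^{-\infty})$.

Put $b_0=c_0=1$. For $j\ge1$, define $c_j(\omega)$ and $b_j(\vartheta,\omega)$ inductively as follows. Choose $c_j$ so that
$$g_j(\vartheta)=\sum_{i=1}^j\Big[(M_ib_{j-i})(\vartheta)-c_i\,b_{j-i}(\vartheta+\omega)\Big]$$
has mean zero, and put $b_j=R_1g_j$. Then $b_j(\vartheta+\omega)-b_j(\vartheta)=g_j(\vartheta)$ on $\DD$, and hence to infinite order there. Take asymptotic sums $b\sim\sum N^{-j}b_j$ and $c\sim\sum N^{-j}c_j$ in the $C^\infty$ topology. By (\ref{expansion}),
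$$UWb=e\big(-NS(k/N)\big)\,c(\omega)\,Wb+\OO_{L^\infty}(N^{-\infty}).$$
Since $U$ is unitary, $|c(\omega)|=1+\OO(N^{-\infty})$ for these $\omega$. We put
$$S_N(x)=S(x)-(2\pi N)^{-1}\arg c(I^{-1}(x)),$$
which is $S+\OO(N^{-2})$ in every $C^r(J)$.

It remains to pass to $\HH_N$. Both $\phi'$ and $\phi'-KV'$ equal $k/N+\OO(K)$. By non-stationary phase, the Fourier coefficients of $Wb$ and of $e(-NKV)Wb$ are $\OO((N+|l|)^{-\infty})$ for $|l-k|\ge C|K|N$. We take $CK_0<\gamma/2$, so that the remaining frequencies satisfy $l/N\in J'$. Restriction to $N^{-1}\Z/\Z$ commutes with multiplication operators. On the frequencies $0<l<N/2$ it is an isometry and commutes with $e(-D^2/2N)$. So we can take $w_k$ to be the normalized restriction of $Wb$.
\end{proof}

\subsection{Proof of Theorem \ref{main}.}
Put
$$F_N(x)=64\pi^2K^{-2}\big(S_N(x)-\tfrac12x^2\big),\qquad\Lambda=\frac{K^2}{32\pi^2}.$$
This is where we use $K\ne0$. By (\ref{action}) and Proposition \ref{quasi}, the $F_N$ are bounded in every $C^r(J)$, and
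$$\|F_N-F_0\|_{C^m(J)}=\OO(K)+\OO(N^{-2}).$$
The right side is at most $\delta$ if $K_0$ is small and $N\ge N_0(K,\eta)$.

Let $B=A+1$, and suppose that $|z_k-z_{k'}|\le2N^{-B}$. Since $|e(t)-1|\ge4\|t\|$, we get
$$\big\|NS_N(k/N)-NS_N(k'/N)\big\|\le\tfrac12N^{-B}.$$
Multiply by $2N$. As $2N^2S_N(k/N)=k^2+\Lambda N^2F_N(k/N)$, the quadratic terms become integers and we obtain (\ref{coincidence}). By Theorem \ref{count}, we can therefore remove $\OO(N^{3/4})$ elements of $\KK_N$ to get a set $\KK_N'$ for which the discs $|z-z_k|\le N^{-B}$ are disjoint. By (\ref{many}), $\#\KK'_N\ge(\frac12-10\gamma)N$ for large $N$.

For $k\in\KK'_N$, let $\Pi_k$ be the spectral projector of $U_N$ for the $k$-th disc. The reflection $q\mapsto-q$ commutes with $U_N$, so $w_{-k}$ is also a quasimode with quasi-eigenvalue $z_k$. By the spectral theorem,
\begin{equation}\label{captured}
\|(1-\Pi_k)w_{\pm k}\|\le N^B\|(U_N-z_k)w_{\pm k}\|=\OO(N^{-\infty}).
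\end{equation}
Up to $\OO(N^{-\infty})$, the frequencies of $w_{\pm k}$ lie in $\pm NJ'$. Hence $\langle w_k,w_{-k}\rangle=\OO(N^{-\infty})$, and $\Pi_k$ has rank at least two. The discs are disjoint and $\dim\HH_N=N$, so
$$\sum_{k\in\KK_N'}(\operatorname{rank}\Pi_k-2)\le N-2\,\#\KK_N'\le20\gamma N .$$
Let $\GG_N$ be the set of $k\in\KK'_N$ for which the rank is exactly two. Then
$$\#\GG_N\ge(\tfrac12-30\gamma)N=(1-\eta)N/2 .$$

For $k\in\GG_N$, the vectors $\Pi_kw_{\pm k}$ form a basis of the range of $\Pi_k$ which is orthonormal up to $\OO(N^{-\infty})$. Together with (\ref{captured}), this proves (ii). It also shows that $U_N-z_k$ is $\OO(N^{-\infty})$ on the range of $\Pi_k$, which proves (i). \qed

\subsection{Proof of Theorem \ref{notqe}.}
The operator $e(bD/N)$ is translation by $b/N$, and
$$N\big(\phi(q+b/N)-\phi(q)\big)=b\phi'(q)+\OO(N^{-1}).$$
So, for a WKB state on $\Gamma_\omega$,
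$$\langle T_N(a,b)w_k,w_k\rangle=\int e(aq+bp)\,d\mu_\omega+\OO(N^{-1}).$$
The operator $T_N(a,b)$ shifts frequencies by $a$, so the cross terms between $w_k$ and $w_{-k}$ are $\OO(N^{-\infty})$. Thus, for the eigenvectors in Theorem \ref{main},
\begin{equation}\label{measure}
\langle T_N(a,b)\psi,\psi\rangle=\int e(aq+bp)\,d\big(|\alpha|^2\mu_\omega+|\beta|^2\mu_{-\omega}\big)+\OO(N^{-1}).
\end{equation}
Since $\DD$ is compact and $\mu_\omega$ is continuous in $\omega$, this identifies the semiclassical measures. Also, $|w_k|=1+\OO(K)+\OO(N^{-1})$, and the sup norm on $\HH_N$ is at most $\sqrt N$ times the $L^2$ norm. This gives $\|\psi\|_{L^\infty}\le2$.

Finally, $p=k/N+\OO(K)+\OO(N^{-1})$ on $\Gamma_\omega$. So (\ref{measure}) gives
$$\operatorname{Re}\langle T_N(0,1)\psi,\psi\rangle=\cos(2\pi k/N)+\OO(K)+\OO(N^{-1}).$$
Each $k\in\GG_N$ accounts for two basis vectors, and $\GG_N$ omits at most $\eta N/2$ integers of $(0,N/2)$. The lower limit in the theorem is therefore at least $\frac12-\eta-\OO(K)$. Take $\eta=\frac18$ and $K_0$ small. \qed

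\section{Separation of quasi-eigenvalues}\label{separation}

We now turn to the proof of Theorem \ref{count}. Write $F=F_N$, $x=k/N$ and $x'=k'/N$, and call $(x,x')\in J^2$ a {\em coincidence} if $k\ne k'$ and (\ref{coincidence}) holds. In that case there is $y\in N^{-2}\Z$ with
\begin{equation}\label{near}
\big|y-\Lambda(F(x)-F(x'))\big|\le N^{-A-2}.
\end{equation}
We show that each line contains few coincidences, and then that few lines contain all of them. Throughout, $\varepsilon=1/36$ and $N$ is large. A polynomial is {\em normalized} if its largest coefficient has modulus one.

\subsection{The determinant lemma.}
The following is the basic lemma of \cite{BP,Pi}, with an error term allowed.

\begin{lemma}\label{det}
There are absolute constants $d$ and $A_0$ with the following property. Let $\nu\in\{1,2\}$, let $\Omega\subset[0,1]^\nu$ be a box with sides at most $N^{-\varepsilon}$, and let $g$ be a real function on $\Omega$ with all derivatives bounded uniformly in $N$. For large $N$, there is a non-zero real polynomial of degree at most $d$ which vanishes at every point $(\xi,y)\in(N^{-2}\Z)^{\nu+1}$ with $\xi\in\Omega$ and $|y-g(\xi)|\le N^{-A_0}$.
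\end{lemma}

\begin{proof}
Let $n=\binom{d+\nu+1}{\nu+1}$ be the number of monomials of degree at most $d$ in $(\xi,y)$. It suffices to show that the determinant $\Delta$ of these monomials at any $n$ of the points is zero. We have $N^{2dn}\Delta\in\Z$.

Replacing each $y$ by $g(\xi)$ changes $\Delta$ by $\OO(N^{-A_0})$. Now expand the $n$ functions $\xi^\alpha g(\xi)^j$ about the center of $\Omega$, and use multilinearity. A term in which the same Taylor monomial occurs in two columns is zero. Hence
$$\Delta=\OO(N^{-\varepsilon E})+\OO(N^{-A_0}),$$
where $E$ is the least possible sum of the degrees of $n$ distinct monomials in $\nu$ variables. Since $E\ge cn^{1+1/\nu}\ge c'\,n\,d^{1+1/\nu}$, we can fix $d$ so that $\varepsilon E>2dn$ for both values of $\nu$. We then fix $A_0>2dn$ for both values of $\nu$. It follows that $\Delta=0$ for large $N$.
\end{proof}

\subsection{Finite type conditions.}
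The transcendence of $F_0$ enters through one elementary fact. A meromorphic function on ${\mathbb C}$ with infinitely many poles satisfies no non-trivial equation $P(x,g(x))=0$, because its poles would be zeros of the leading coefficient of $P$.

We parametrize the lines $x'=ax+b$ by $a=1+\rho\alpha$ and $b=\rho\beta$, where $\rho\ge0$ and $|\alpha|+|\beta|=1$. Put
\begin{equation}\label{normalized}
G^F_{\rho,\alpha,\beta}(x)=-(\alpha x+\beta)\int_0^1F'\big(x+t\rho(\alpha x+\beta)\big)\,dt .
\end{equation}
For $\rho>0$ this is $\rho^{-1}(F(x)-F(ax+b))$. The division by $\rho$ will give estimates which are uniform for lines close to the diagonal.

\begin{lemma}\label{type}
There are $m_1\in{\mathbb N}$ and $c,\delta>0$, depending only on $J$, with the following property. Let $\|F-F_0\|_{C^{m_1+1}(J)}\le\delta$, and let $P$ be a normalized polynomial of degree at most $d$, in two variables in (i) and three in (ii).
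\begin{itemize}
\item (i) If $0\le\rho\le3$ and $x,\,ax+b\in J$, then some derivative of order at most $m_1$ of the function $P(x,G^F_{\rho,\alpha,\beta}(x))$ has modulus at least $c$ at $x$.
\item (ii) At every point of $J^2$, some partial derivative of order at most $m_1$ of the function $P(x,x',F(x)-F(x'))$ has modulus at least $c$.
\end{itemize}
Derivatives of order zero are allowed.
\end{lemma}

\begin{proof}
First take $F=F_0$. We claim that neither analytic function vanishes identically.

In (i), it suffices to check that $G^{F_0}_{\rho,\alpha,\beta}$ has infinitely many poles. This is clear if $\rho=0$, when the function is $-(\alpha x+\beta)F_0'(x)$. It is also clear if $a=0$. Otherwise, suppose that $F_0(x)-F_0(ax+b)$ has only finitely many poles. Comparing principal parts at large integers $n$ gives $an+b\in\Z$ and $a^2=1$. So $a=\pm1$ and $b\in\Z$. Since some $x\in(0,\frac12)$ has $ax+b\in(0,\frac12)$, this forces $(a,b)=(1,0)$, which is impossible for $\rho>0$.

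In (ii), fix $x'$ such that $P(\cdot,x',\cdot)\ne0$, and note that $F_0(x)-F_0(x')$ has infinitely many poles as a function of $x$. This proves the claim.

So, at each point, some derivative is non-zero. The data $(P,x,\rho,\alpha,\beta)$ in (i) and $(P,x,x')$ in (ii) range over compact sets, and the derivatives depend continuously on them. A finite covering gives uniform $m_1$ and $c$ for $F_0$. By (\ref{normalized}), replacing $F_0$ by $F$ changes each of these derivatives by $\OO(\delta)$. It remains to halve $c$ and take $\delta$ small.
\end{proof}

We take this value of $\delta$ in Theorem \ref{count}, together with $m=m_1+1$ and $A=\max(A_0,11m_1)$.

\subsection{Coincidences on a line.}

\begin{lemma}\label{line}
Every line contains $\OO(N^\varepsilon)$ coincidences, uniformly in the line.
\end{lemma}

\begin{proof}
Exchanging $x$ and $x'$ if necessary, we write the line as $x'=ax+b$ with $|a|\le1$. If it contains a coincidence, then $|b|\le1$ and
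$$N^{-1}\le|x'-x|\le\rho=|a-1|+|b|\le3 .$$
Divide the interval $\{x\in J;\ ax+b\in J\}$ into $\OO(N^\varepsilon)$ intervals of length at most $N^{-\varepsilon}$. Fix one of them, and apply Lemma \ref{det} to $g=\Lambda\rho\,G^F_{\rho,\alpha,\beta}$. We get a polynomial vanishing at the points $(x,y)$ given by (\ref{near}). Rescale its second variable by $\Lambda\rho$ and normalize it. This gives $P$ with $P(x,y/\Lambda\rho)=0$. Hence the function $\Psi(x)=P(x,G^F_{\rho,\alpha,\beta}(x))$ is $\OO(N^{-A-1})$ at every coincidence in the interval.

The derivatives of $\Psi$ are uniformly bounded. By Lemma \ref{type} (i), there is therefore $j\le m_1$ such that $|\Psi^{(j)}|\ge c/2$ on the whole interval. Suppose that the interval contains $j+1$ coincidences. They are $N^{-1}$-separated, so the $j$-th divided difference of $\Psi$ at these points is $\OO(N^{j-A-1})=o(1)$. But this divided difference is a value of $\Psi^{(j)}/j!$, which is a contradiction. So each interval contains at most $m_1$ coincidences.
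\end{proof}

\subsection{Proof of Theorem \ref{count}.}
Divide $J^2$ into $\OO(N^{2\varepsilon})$ squares of side at most $N^{-\varepsilon}$, and fix one of them, $\Omega$. We claim that the coincidences in $\Omega$ lie on $\OO(N^{2/3})$ lines.

By Lemma \ref{det} with $\nu=2$, there is a normalized polynomial $P$ of degree at most $d$ such that
$$\Psi(x,x')=P\big(x,x',F(x)-F(x')\big)$$
is $\OO(N^{-A})$ at every coincidence in $\Omega$. Fix $r\ge\max(m_1,A/\varepsilon)$, and let $Y$ be the Taylor polynomial of $\Psi$ of degree $r$ at the center of $\Omega$. Its coefficients are uniformly bounded, and $\Psi-Y=\OO(N^{-A})$ on $\Omega$. So, for a suitable constant $C$, every coincidence in $\Omega$ satisfies
$$|Y|\le\tau:=CN^{-A}.$$

By Lemma \ref{type} (ii), there are $j\le m_1$ and a unit vector $v$ such that $|\partial_v^jY|\ge c'>0$ on the $N^{-\varepsilon}$-neighbourhood of $\Omega$. If $j=0$, then $\Omega$ contains no coincidences. If $j\ge1$, divided differences show that a segment in this neighbourhood, parallel to $v$, on which $|Y|\le\tau$ has length $\OO(\tau^{1/j})$. Since $A\ge11m_1$, every coincidence in $\Omega$ lies within $N^{-10}$ of the algebraic curve
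$$Z=\{Y^2=\tau^2\}.$$

The curve $Z$ has degree at most $2r$. Cut it at its singular points, its inflection points and its points of slope $\pm1$, treating any linear components separately. By B\'ezout's theorem, $Z\cap[0,1]^2$ then consists of $\OO_r(1)$ points and arcs. Each arc is the graph of a convex or concave function, with slope at most one in modulus, over one of the axes.

For $M\ge1$, such an arc splits into $\OO(M)$ pieces of length at most $M^{-1}$, on each of which the slope varies by at most $M^{-1}$. Each piece lies in a rectangle with sides $\OO(M^{-1})$ and $\OO(M^{-2})$. Take $M=C_1N^{2/3}$ with $C_1$ large, and enlarge each rectangle by $N^{-10}$ on every side. The enlarged rectangles have area less than $N^{-2}$. On the other hand, three non-collinear points of $N^{-1}\Z^2$ span a triangle of area at least $\frac12N^{-2}$, and this cannot fit in such a rectangle. So the coincidences in each rectangle are collinear, which proves the claim.

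Combining the claim with Lemma \ref{line}, the total number of coincidences is
$$\OO\big(N^{2\varepsilon}\cdot N^{2/3}\cdot N^\varepsilon\big)=\OO(N^{3/4}).$$
This proves Theorem \ref{count}, and with it Theorems \ref{main} and \ref{notqe}. \qed

\section{The example of the free rotor}\label{example}

When $K=0$, every circle $p=\mathrm{const}$ is invariant, and the WKB states $e(kq)$ are exact eigenvectors, with eigenvalues $e(-k^2/2N)$. Nevertheless, Theorems \ref{main} and \ref{notqe} both fail.

\begin{proposition}\label{free}
Let $K=0$ and $N=2\ell_1\cdots \ell_t$, where the $\ell_i$ are the first $t$ odd primes. Then $U_N$ has orthonormal eigenbases which are quantum ergodic as $t\to\infty$.
\end{proposition}

\begin{proof}
The group $\{\pm1\}^t$ acts on $\Z/N\Z$ by changing the signs of the residues modulo the $\ell_i$ and fixing the residue modulo $2$. This action preserves $k^2$ modulo $2N$. So, for each orbit $X$, the span of the $e(kq)$, $k\in X$, lies in an eigenspace. We identify $X$ with a quotient of the group and use the characters of this quotient as Fourier coefficients. This gives an orthonormal basis of the span, all of whose coefficients have modulus $|X|^{-1/2}$.

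Let $a\ne0$. Then $\sum_j|\langle T_N(a,b)\psi_j,\psi_j\rangle|$ is at most the number of $k$ for which $k$ and $k+a$ lie in the same orbit. Such $k$ satisfy $2ka+a^2\equiv0$ modulo $2N$, so there are at most $2|a|$ of them. Since each matrix element has modulus at most one, (\ref{qe}) follows.

Let $a=0$ and $b\ne0$. Then $\langle T_N(0,b)\psi_j,\psi_j\rangle$ is the average of $e(bk/N)$ over the orbit $X$ to which $\psi_j$ belongs. By the Chinese remainder theorem, its modulus is
$$\prod_{i=1}^t\big|\cos(2\pi bc_ik/\ell_i)\big|,\qquad k\in X,$$
where $c_i$ is the inverse of $N/\ell_i$ modulo $\ell_i$. The mean of $\cos^2(2\pi bc_ik/\ell_i)$ over $k$ modulo $\ell_i$ is $\frac12$ unless $\ell_i$ divides $b$. So the left side of (\ref{qe}) is $\OO_b(2^{-t})$.
\end{proof}

In particular, the threshold $N_0(K,\eta)$ in Theorem \ref{main} cannot be chosen independently of $K$. Indeed, for $N$ as in Proposition \ref{free}, the operator $U_N$ at $K=0$ has $o(N)$ distinct eigenvalues. For fixed $N$ and $K\to0$, the eigenvalues of $U_N$ converge to these, and so they cannot meet $(1-\eta)N/2$ disjoint discs of radius $N^{-B}$. Thus an arbitrarily weak kick forces localization, but only once $N$ is large enough to resolve the transcendental term in (\ref{action}).

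\end{document}
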